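\documentclass[11pt]{amsart}

\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title[The LLL in $O(\log n)$ rounds under the original criterion]{The Lov\'asz Local Lemma in $O(\log n)$ distributed rounds under the original criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lov\'asz Local Lemma (LLL) guarantees that $n$ bad events of probability at most $p$ and dependency degree at most $d$ can all be avoided when $ep(d+1)\le 1$. Given constant slack in this criterion, the algorithm of Moser \& Tardos (2010) finds such an outcome in $O(\log^2 n)$ distributed rounds. Chung, Pettie \& Su (2014) and Ghaffari (2016) improved this to $O(\log d\log n)$. Bounds of $O(\log n)$ or better for general $d$ have required criteria which are stronger by a power of $d$.

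We give an $O(\log n)$-round algorithm in the LOCAL model for all $d$, under the original criterion with any constant slack. It works more generally under the Shearer criterion with constant slack. The algorithm schedules an execution of the Moser--Tardos algorithm without computing any maximal independent set.

We also implement the algorithm in $O(\log n)$ time on a randomized CRCW PRAM, for symmetric instances whose events can be evaluated in constant time, such as $k$-SAT.
\end{abstract}

\maketitle

\section{Introduction}

The Lov\'asz Local Lemma (LLL) \cite{EL} shows that a collection of unlikely events with limited dependence can be avoided simultaneously. We use the standard variable setting. There are finitely many independent random variables $X_i$ and a set $\cB$ of $n\ge2$ \emph{bad events}. Each $B\in\cB$ is determined by a nonempty set $S_B$ of variables. We call $A,B$ \emph{adjacent} if $S_A\cap S_B\neq\emptyset$, and write $N(B)$ for the set of events adjacent to $B$, including $B$ itself. This defines the \emph{dependency graph}. A set of events is \emph{independent} if no two distinct members are adjacent.

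If every bad event has probability at most $p$ and is adjacent to at most $d$ others, then the LLL gives an assignment avoiding $\cB$ provided that $ep(d+1)\le1$. We say that this \emph{symmetric criterion} holds \emph{with $\epsilon$-slack}, for $\epsilon\in(0,1]$, if
\begin{equation}\label{eq:sym}
ep(d+1)(1+\epsilon)\le 1 .
\end{equation}
Moser \& Tardos \cite{MT} showed that the following procedure finds such an assignment.

\begin{algorithm}[H]
\begin{algorithmic}[1]
\State Sample every variable.
\While{there is a true bad event}
\State Select a nonempty independent set of true events, and resample their variables.
\EndWhile
\end{algorithmic}
\caption{The Resampling Algorithm}
\label{alg:mt}
\end{algorithm}

We call one iteration of the loop a \emph{step}. Any selection rule is allowed. This paper is about finding a rule which is fast in a network.

\subsection{Distributed algorithms for the LLL}
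In the LOCAL model, each bad event is a processor with a unique identifier. It knows $n$, $\epsilon$, its own event and the distributions of its own variables. In each \emph{round} it may compute freely and exchange messages of any size with its neighbors in the dependency graph. The processors must output consistent values for their variables, avoiding $\cB$ with high probability.\footnote{\emph{With high probability} (whp) means with probability at least $1-n^{-c}$, for any constant $c$ chosen in advance.} The problem has many applications to coloring and a central role in distributed complexity theory \cite{CPS,CP}.

Moser \& Tardos select a maximal independent set (MIS) of the true events in each step. Under (\ref{eq:sym}) this takes $O(\epsilon^{-1}\log n)$ steps, and so $O(\epsilon^{-1}\log^2n)$ rounds using Luby's algorithm \cite{Luby}. Chung, Pettie \& Su \cite{CPS} gave two faster algorithms. The first takes $O(\epsilon^{-1}\log n)$ rounds, but requires $epd^2(1+\epsilon)\le1$. The second works under (\ref{eq:sym}) and computes a weak form of MIS in each step, in $O(\log^2d)$ rounds. Ghaffari \cite{Gha} reduced this cost to $O(\log d)$. His bound gives $O(\log n)$ rounds in total when the slack is a power of $d$. For constant slack and $d=n^{\Omega(1)}$ it gives only $O(\log^2n)$.

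Another line of work obtains sublogarithmic running times from stronger criteria \cite{FG,RG,Dav}. Most recently, Flin, Ghaffari, Halld\'orsson, Maus \& Nolin \cite{FGHMN} achieved $\poly(\log\log n)$ rounds for all $d$ when $pd^{1000}<1$. These results do not apply under (\ref{eq:sym}).

The question left by \cite{CPS} is thus whether one algorithm can have both the original criterion and the $O(\log n)$ running time. A faster general MIS routine cannot achieve this, because MIS itself needs a growing number of rounds \cite{KMW}, and in fact a nearly logarithmic number \cite{KhS}.

\subsection{Overview of our results}
In Sections~\ref{sec:alg} and \ref{sec:analysis} we answer this question affirmatively.

\begin{theorem}\label{thm:sym}
If $ep(d+1)(1+\epsilon)\le1$, then there is a randomized LOCAL algorithm which whp finds an assignment avoiding $\cB$ in $O(\epsilon^{-1}\log n)$ rounds.
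\end{theorem}

The same algorithm handles the Shearer criterion, which we recall in Section~\ref{sec:shearer}.

\begin{theorem}\label{thm:shearer}
If the Shearer criterion holds with $\epsilon$-slack, then there is a randomized LOCAL algorithm which whp finds an assignment avoiding $\cB$ in $O(\epsilon^{-1}\log(2/\epsilon)\log n)$ rounds.
\end{theorem}

Neither theorem restricts the degree, the number of variables in an event, or the form of the events. For example, let $k\ge5$ and consider a $k$-uniform hypergraph with $n$ edges, each meeting at most $2^{k-3}$ others. Theorem~\ref{thm:sym} two-colors it in $O(\log n)$ rounds, where the bound of \cite{Gha} is $O(k\log n)$.

In Section~\ref{sec:pram} we give a parallel implementation.

\begin{theorem}\label{thm:pram}
Suppose (\ref{eq:sym}) holds for a constant $\epsilon>0$. Suppose there are $\poly(n)$ variables, each occupying one machine word, and that variables can be sampled and events evaluated in $O(1)$ time with $\poly(n)$ processors. Then a randomized CRCW PRAM with $\poly(n)$ processors can whp find an assignment avoiding $\cB$ in $O(\log n)$ time.
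\end{theorem}

The table compares these bounds with earlier randomized algorithms, for constant $\epsilon$.

\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
Model & Criterion & Reference & Time\\
\hline\hline
\multicolumn{4}{|c|}{Previous results}\\
\hline
LOCAL & Shearer, $\epsilon$-slack & \cite{MT,KS} & $O(\log^2 n)$\\
LOCAL & $ep(d+1)(1+\epsilon)\le1$ & \cite{CPS,Gha} & $O(\log d\log n)$\\
LOCAL & $epd^2(1+\epsilon)\le1$ & \cite{CPS} & $O(\log n)$\\
LOCAL & $pd^{1000}<1$ & \cite{FGHMN} & $\poly(\log\log n)$\\
CRCW PRAM & $ep(d+1)(1+\epsilon)\le1$ & \cite{MT,HH} & $O(\log^2 n)$\\
\hline\hline
\multicolumn{4}{|c|}{This paper}\\
\hline
LOCAL & $ep(d+1)(1+\epsilon)\le1$ & Theorem~\ref{thm:sym} & $O(\log n)$\\
LOCAL & Shearer, $\epsilon$-slack & Theorem~\ref{thm:shearer} & $O(\log n)$\\
CRCW PRAM & $ep(d+1)(1+\epsilon)\le1$ & Theorem~\ref{thm:pram} & $O(\log n)$\\
\hline
\end{tabular}
\end{center}

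\medskip
Our algorithm is an execution of Algorithm~\ref{alg:mt} in which, after preprocessing, each step costs $O(1)$ rounds. Each true event has a \emph{desire level}, which is doubled or halved according to the competition around it, as in the MIS algorithms of Scott, Jeavons \& Xu \cite{SJX} and Ghaffari \cite{Gha}. The difficulty is to choose the initial level of an event which has just become true. If it is too high, newly true events can keep a neighborhood congested. If it is as low as $1/d$, each link in a chain of $\log n$ resamplings can wait $\log d$ steps.

We choose initial levels with two properties: those introduced in one step sum to a small constant over a neighborhood, and their \emph{product} along any chain is at least $n^{-O(1)}$ for constant $\epsilon$. A single link may then wait a long time, but the whole chain waits only $O(\log n)$ steps. To compute these levels we fix all future samples in advance and list every resampling history which they permit, a technique due to Haeupler \& Harris \cite{HH}. We also need a bound on the number of later resamplings which depend on a given one; this is proved in Section~\ref{sec:wd}.

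No execution of Algorithm~\ref{alg:mt} can use $o(\log n)$ steps in general, as $n$ nonadjacent events of probability $1/10$ show. For arbitrary LOCAL algorithms the known lower bound is $\Omega(\log\log n)$ \cite{Bra}, and we do not determine whether $o(\log n)$ rounds suffice under (\ref{eq:sym}).

\subsection{The Shearer criterion}\label{sec:shearer}
A positive vector $\tilde p$ indexed by $\cB$ satisfies the \emph{Shearer criterion} if
$$
Q_U(\tilde p):=\sum_{\substack{I\subseteq U\\ I\text{ independent}}}(-1)^{|I|}\prod_{B\in I}\tilde p(B)>0\qquad\text{for all }U\subseteq\cB .
$$
This is the most general LLL criterion which depends only on the probabilities and the dependency graph \cite{She,SS}. It is implied by the symmetric and the asymmetric LLL criteria. An instance satisfies it \emph{with $\epsilon$-slack} if there is a positive vector $p$, with $p(B)\ge P(B)$ for all $B$, such that $(1+\epsilon)p$ satisfies it.

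We fix such a vector for the rest of the paper; it is used only in the analysis. In the \emph{symmetric case}, where (\ref{eq:sym}) holds, we let $d\le n-1$ be the actual maximum degree and take
\begin{equation}\label{eq:pmin}
p(B)=\frac1{e(d+1)(1+\epsilon)}\ge\frac1{6n}.
\end{equation}
We assume $\epsilon\ge1/n$, since otherwise we can afford to gather each connected component at one processor. Let $\lambda=a\ln n$, where the large constant $a$ controls the failure probability, and set
$$
z=1+\epsilon/2,\qquad L=\lceil 3\lambda/\epsilon\rceil,\qquad
K=\begin{cases}L&\text{in the symmetric case,}\\ \lceil 6L/\epsilon\rceil&\text{in general.}\end{cases}
$$
Since $\ln z\ge 1-1/z\ge\epsilon/3$, we have $z^L\ge e^\lambda$. We will prove a bound of $O(L\log(2K/L))$ rounds, which gives both Theorem~\ref{thm:sym} and Theorem~\ref{thm:shearer}. Here and below, $\log$ is to base $2$.

\section{Witness DAGs and their sizes}\label{sec:wd}

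\subsection{Resampling tables and witness DAGs}
We recall some notions from \cite{MT,HH}. The \emph{resampling table} $R$ contains independent samples $R(i,1),R(i,2),\dots$ of each variable $X_i$. After $j$ resamplings of $X_i$, its value is $R(i,j+1)$.

\begin{definition}[Witness DAG]
A \emph{witness DAG} (WD) is a finite, possibly empty, directed acyclic graph with nodes labeled by bad events, in which two distinct nodes are joined by an edge if and only if their labels are adjacent. We write $|G|$ for the number of nodes of $G$. The \emph{weight} $w(G)$ is the product of $p(B)$ over the labels of its nodes.
\end{definition}

The nodes labeled $B$ are linearly ordered, and we give the $k$th of them the name $(B,k)$. Two WDs are the same if they have the same named nodes and edges. A \emph{prefix} of $G$ is a subgraph induced on a set of nodes closed under taking in-neighbors. Nodes keep their names in a prefix. We write $G(U)$ for the smallest prefix containing the nodes $U$. The \emph{descendants} of a node are the nodes reachable from it, including itself.

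The \emph{product} $GG'$ is the disjoint union of $G$ and $G'$, with an edge from each node of $G$ to each node of $G'$ having an adjacent label. For fixed $G$, the map $G'\mapsto GG'$ is a bijection from all WDs to the WDs having $G$ as a prefix. Also $w(GG')=w(G)w(G')$. We regard an independent set of events as a WD without edges.

Let $\Gamma(B)$ be the set of WDs which have exactly one sink, labeled $B$. A WD $G$ is \emph{collectible to $B$} if all its sinks have labels in $N(B)$, or equivalently if $G\{B\}\in\Gamma(B)$.

\begin{definition}[Compatibility]
Let $v$ be a node of $G$ labeled $B$. For $i\in S_B$, let $j_i$ be the number of in-neighbors of $v$ whose labels involve $X_i$. We say $v$ \emph{reads} the cells $R(i,j_i+1)$. The WD $G$ is \emph{compatible} with $R$ if the label of each node is true on the cells which it reads. Let $\Gamma^R$ be the set of compatible WDs with exactly one sink.
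\end{definition}

Distinct nodes read disjoint cells, so $G$ is compatible with probability at most $w(G)$. A node reads the same cells in every prefix containing it, so prefixes of a compatible WD are compatible.

If Algorithm~\ref{alg:mt} resamples the sets $I_1,\dots,I_t$ in its first $t$ steps, its \emph{history} is $\hat G_t=I_1I_2\cdots I_t$. Each node of $\hat G_t$ reads the values which were current when it was resampled, so $\hat G_t$ is compatible. So is $\hat G_tJ$, for any independent set $J$ of events which are true after step $t$. These facts hold for every selection rule, including rules which inspect $R$.

\subsection{Counting witness DAGs}
WDs are the heaps of pieces of \cite{CF,Vie}. We use one known fact about them.

\begin{theorem}[\cite{CF,SS,KS}]\label{thm:finite}
If $\tilde p$ satisfies the Shearer criterion, then the total weight of all WDs, with weights computed from $\tilde p$, is finite and equal to $1/Q_{\cB}(\tilde p)$.
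\end{theorem}

For $1\le\theta\le1+\epsilon$ we may therefore define the finite sums
$$
Z=\sum_Gw(G),\qquad
\mu_\theta(B)=\sum_{\tau\in\Gamma(B)}w(\tau)\theta^{|\tau|},\qquad
C_\theta(B)=\sum_{G\text{ collectible to }B}w(G)\theta^{|G|}=\frac{\mu_\theta(B)}{\theta p(B)} .
$$
The first bound below follows from \cite{HH}, and the second from the sign pattern of the cluster expansion \cite{SS}. We include a direct proof of both.

\begin{proposition}\label{prop:count}
For every $B$ we have $\mu_z(B)\le 3n$ and $C_z(B)\ge C_1(B)^z$.
\end{proposition}
\begin{proof}
Call $\tau\in\Gamma(B)$ \emph{primitive} if it has only one node labeled $B$. Let $y(\theta)$ be the sum of $w(\tau)\theta^{|\tau|}$ over primitive $\tau$. Every member of $\Gamma(B)$ is uniquely a product of primitive ones: the first $k$ factors form the prefix generated by $(B,k)$. Conversely, every nonempty product of primitive members lies in $\Gamma(B)$. Hence $\mu_\theta(B)=\sum_{k\ge1}y(\theta)^k$. Finiteness gives $y(1+\epsilon)<1$, and so $y(z)\le z/(1+\epsilon)$. Thus $\mu_z(B)\le z/(1+\epsilon-z)\le3/\epsilon\le3n$.

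Next write $N(B)=\{A_1,\dots,A_k\}$. A WD collectible to $B$ factors uniquely as $G_1\cdots G_k$, where each $G_j$ is either empty or a member of $\Gamma(A_j)$ with no label among $A_1,\dots,A_{j-1}$. Indeed, $G_1$ must be the prefix generated by the nodes labeled $A_1$; remove it and repeat. Every such product is collectible to $B$. Factoring each $G_j$ into primitive WDs gives
$$
C_\theta(B)=\prod_{j=1}^k\frac1{1-y_j(\theta)},\qquad \ln C_\theta(B)=\sum_{j=1}^k\sum_{i\ge1}\frac{y_j(\theta)^i}{i},
$$
where $y_j(\theta)$ sums $w(\tau)\theta^{|\tau|}$ over the primitive members of $\Gamma(A_j)$ avoiding $A_1,\dots,A_{j-1}$. As $y_j(z)\ge zy_j(1)$, we get $\ln C_z(B)\ge z\ln C_1(B)$.
\end{proof}

The sum $\mu_z$ controls the number of ancestors of a resampling. We also need to control its descendants. These do not form a prefix, so their weight does not directly bound their probability. We get around this by averaging over all WDs, where the direction of time can be reversed.

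\begin{proposition}\label{prop:desc}
The probability that some WD compatible with $R$ has a node with more than $L$ descendants is at most $3n^2e^{-\lambda}$.
\end{proposition}
\begin{proof}
For a node $v$ of a WD $H$, let $F_H(v)$ be its set of descendants, and put
$$
f(H)=\sum_{v\in H}z^{|F_H(v)|-1}=\sum_{v\in H}\ \sum_{U\subseteq F_H(v)\setminus\{v\}}(z-1)^{|U|}.
$$
Group the pairs $(v,U)$ according to the prefix $H(U\cup\{v\})$. Reachability between nodes of a prefix is the same in the prefix as in $H$. Therefore $f(H)=\sum_{G\text{ prefix of }H}g(G)$, where $g(G)\ge0$ is the sum of $(z-1)^{|U|}$ over the pairs with $v\in G$, $U\subseteq F_G(v)\setminus\{v\}$ and $G(U\cup\{v\})=G$.

Prefixes of compatible WDs are compatible, and the WDs with a given prefix $G$ have total weight $w(G)Z$. Hence
$$
\bE\Bigl[\sup_{H\text{ compatible}}f(H)\Bigr]\le\sum_Gg(G)w(G)=\frac1Z\sum_Hw(H)f(H).
$$
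Given $(H,v)$, let $F$ be the WD induced on $F_H(v)$. Then $H=H'F$ for a prefix $H'$, and $v$ is the only source of $F$. The pair $(H',F)$ determines $(H,v)$. Reversing all edges is a weight-preserving bijection between WDs with one source and WDs with one sink. Thus
$$
\frac1Z\sum_Hw(H)f(H)\le\frac1Z\sum_{H'}w(H')\sum_{F\text{ with one source}}w(F)z^{|F|}=\sum_B\mu_z(B)\le3n^2 .
$$
A node with more than $L$ descendants forces $f(H)\ge z^L\ge e^\lambda$. Now apply Markov's inequality.
\end{proof}

\subsection{Good tables}
Call an event $B$ \emph{relevant} if $\Gamma(B)\cap\Gamma^R\neq\emptyset$. Any event which is ever true during an execution is relevant.

\begin{definition}[Good table]
The table $R$ is \emph{good} if it has the following properties.
\begin{enumerate}
\item[(R1)] We have $|\Gamma^R|\le e^\lambda$, and every member of $\Gamma^R$ has at most $L$ nodes.
\item[(R2)] Every node of every compatible WD has at most $L$ descendants.
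\item[(R3)] Every compatible WD which is collectible to a relevant event has at most $K$ nodes.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:good}
The table is good with probability $1-O(n^3e^{-\lambda})$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:count}, we have $\bE|\Gamma^R|\le3n^2$, and the expected number of members of $\Gamma^R$ with more than $L$ nodes is at most $3n^2z^{-L}$. This gives (R1). Proposition~\ref{prop:desc} gives (R2).

For (R3), fix $B$. The probability that some compatible WD with more than $K$ nodes is collectible to $B$ is at most $C_z(B)z^{-K}$. In the symmetric case this is at most $18n^2e^{-\lambda}$, by (\ref{eq:pmin}). In the general case, if $C_z(B)\le e^L$ it is at most $e^{L-2L}\le e^{-\lambda}$. If instead $C_z(B)>e^L$, then by Proposition~\ref{prop:count} the probability that $B$ is relevant is at most
$$
\mu_1(B)=p(B)C_1(B)\le p(B)C_z(B)^{1/z}\le\mu_z(B)\,C_z(B)^{-\epsilon/3}\le3ne^{-\lambda}.
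$$
A union bound over $B$ completes the proof.
\end{proof}

\section{A new distributed algorithm for the LLL}\label{sec:alg}

We describe the algorithm for a good table. If the table is not good, the processors may stop with arbitrary output, and we count this as a failure.

\subsection{Jobs and families}
By \emph{time $t$} we mean the moment just after step $t$. Time $0$ is the start.

\begin{definition}[Job]
A \emph{job} $x$ is \emph{born} at the event $B_x$ at time $t$ if $B_x$ is true at time $t$, and either $t=0$ or some event of $N(B_x)$ was resampled in step $t$. The job is \emph{alive} until the next step in which an event of $N(B_x)$ is resampled. If that event is $B_x$, the job \emph{fires}.
\end{definition}

At any time the true events are exactly the events with a live job, and each has one such job. We apply terms such as adjacent, independent and identifier to jobs through their events.

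A job born at time $0$ is a \emph{root}. The \emph{parent} of a job $x$ born at time $t\ge1$ is the job of least identifier among those which fired in $N(B_x)$ in step $t$. Following parents gives the \emph{lineage} of $x$, which is the sequence of jobs from a root to $x$. Its length is the \emph{depth} $\ell(x)$. Jobs with the same root form a \emph{family}.

If $x$ is alive at time $t$, let $\tau_x$ be the prefix of $\hat G_t\{B_x\}$ generated by the new node. It lies in $\Gamma^R$ and does not change while $x$ is alive. If $x$ fires, then $\tau_x$ is the prefix of the history generated by that resampling. If $v$ is the parent of $x$, then $\tau_v$ is a proper prefix of $\tau_x$. In particular $\ell(x)\le|\tau_x|\le L$.

\subsection{Initial desire levels}
For $\tau\in\Gamma^R$, define recursively
$$
D(\tau)=1+\sum_{\substack{\tau'\in\Gamma^R\\ \tau\text{ is a proper prefix of }\tau'}}D(\tau').
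$$
This counts the chains in $\Gamma^R$, under the prefix order, which start at $\tau$. A chain is determined by its last member and the set of sinks of its members. So (R1) gives
\begin{equation}\label{eq:D}
1\le D(\tau)\le e^\lambda2^L .
\end{equation}

Let $\eta=1/64$. For a job $v$ which fires in step $t$, let $r(v)\ge1$ be the number of jobs of its family which fire in step $t$ within distance $4$ of $B_v$, including $v$. For each child $x$ of $v$, define its \emph{share} $s(x)$ by
$$
\kappa(v)=\frac{\ell(v)}{K\,r(v)},\qquad s(x)=\eta\,\kappa(v)\,\frac{D(\tau_x)}{D(\tau_v)} .
$$
The children of $v$ have distinct events and hence distinct WDs. Therefore
\begin{equation}\label{eq:children}
\sum_{x\text{ child of }v}s(x)\le\eta\,\kappa(v).
\end{equation}

Each job also receives a positive \emph{mass} $m(x)$ and an \emph{initial level} $\pi(x)$. Let $\sigma_t(B)$ be the total mass of all jobs born in $N(B)$ at times $0,\dots,t$, whether or not they are still alive. A root has $m(x)=1$ and $\pi(x)=\eta/n$. A job born at time $t\ge1$ with parent $v$ has
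\begin{equation}\label{eq:init}
m(x)=s(x)\,\sigma_{t-1}(B_v),\qquad \pi(x)=s(x)\,\frac{m(x)}{\sigma_t(B_x)} .
\end{equation}
Thus a job starts at a low level if it is born in a neighborhood of large mass. If it later fires, its children receive masses proportional to that of the whole neighborhood. This will make the delays along a lineage telescope.

\subsection{The algorithm}
Every live job $x$ has a desire level $q(x)$. Let $c_t(B)$ be the sum of the levels of the live jobs in $N(B)$ at the start of step $t$. Let $T$ be a sufficiently large constant multiple of $L\log(2K/L)$, rounded to an integer.

\begin{algorithm}[H]
\begin{algorithmic}[1]
\State Sample $R$. Each event $B$ lists the WDs $\tau\in\Gamma(B)\cap\Gamma^R$ and their values $D(\tau)$.
\State Set $X_i=R(i,1)$ for all $i$, and $q(x)=\pi(x)$ for each root $x$.
\For{$t=1,\dots,T$}
\State Call a live job $x$ \emph{active} if $c_t(B_x)\le1/4$, and \emph{congested} otherwise.
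\State Mark each active job $x$ independently with probability $q(x)$.
\State Fire each marked job which has no adjacent marked job of smaller identifier.
\State For each job which remains alive, double $q(x)$ if it was active and halve it otherwise.
\State For each newly born job, compute (\ref{eq:init}) and set $q(x)=\pi(x)$.
\EndFor
\State Output the current assignment.
\end{algorithmic}
\caption{Resampling with inherited desire levels}
\label{alg:main}
\end{algorithm}

The marks use fresh coins, independent of $R$. The jobs fired in one step are independent, so this is an execution of Algorithm~\ref{alg:mt}, possibly with some idle steps.

\begin{proposition}\label{prop:local}
Algorithm~\ref{alg:main} can be executed in $O(L+T)$ LOCAL rounds.
\end{proposition}
\begin{proof}
The event of least identifier involving $X_i$ samples $R(i,1),\dots,R(i,L+1)$. By (R1), no other cells are needed. Any member of $\Gamma^R$ with a node labeled $B$ has all its labels within distance $L$ of $B$. So line 1 can be performed after gathering the instance and the table within distance $L+1$.

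When a job $v$ fires, it announces $\tau_v$, $D(\tau_v)$, its depth and its root to all events within distance $4$. The WD of a new job $x$ is the union of the WDs of all jobs fired so far in $N(B_x)$, with a new sink added. Every other quantity in a step is a sum or comparison over a ball of constant radius. So each step takes $O(1)$ rounds.
\end{proof}

\section{Analysis of the algorithm}\label{sec:analysis}

Throughout this section we fix a good table $R$. The only remaining randomness is in the marks.

\subsection{Bounds on the initial levels}
The statements in this subsection hold for every outcome of the marks.

\begin{proposition}\label{prop:kraft}
Let $B$ be relevant and $t\ge1$.
\begin{enumerate}
\item[(a)] The sum of $\kappa(v)$ over the jobs which fire in $N(B)$ in step $t$ is at most $1$.
\item[(b)] If $J$ is an independent set of jobs born in $N(B)$ at time $t$, then $\sum_{x\in J}s(x)\le\eta$.
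\end{enumerate}
\end{proposition}
\begin{proof}
For (a), let $V$ be the set of jobs in the statement, and let $G$ be the prefix of $\hat G_t$ generated by their nodes. For (b), let $V$ be the set of parents of the jobs in $J$, and let $G$ be the prefix of $\hat G_tJ$ generated by the new nodes. In both cases $G$ is compatible and collectible to $B$, so $|G|\le K$ by (R3). Also, $G$ contains the node of every job in the lineage of every $v\in V$. By (\ref{eq:children}), it suffices in both cases to show that $\sum_{v\in V}\kappa(v)\le1$.

The jobs of $V$ fire in step $t$ within distance $2$ of $B$, and hence within distance $4$ of each other. If a family has $k$ members in $V$, each of them therefore has $r(v)\ge k$. So this family contributes at most $\ell(v^*)/K$ to the sum, where $v^*$ is its deepest member in $V$. The lineage of $v^*$ accounts for $\ell(v^*)$ nodes of $G$, and lineages in different families are disjoint. The sum is thus at most $|G|/K\le1$.
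\end{proof}

The next proof uses the random-order argument familiar from the Caro--Wei bound.

\begin{proposition}\label{prop:arrival}
Let $B$ be relevant and $t\ge0$. The initial levels of the jobs born in $N(B)$ at time $t$ sum to at most $\eta$.
\end{proposition}
\begin{proof}
This is immediate for $t=0$. For $t\ge1$, give each of these jobs an independent exponential clock of rate $m(x)$. Let $J$ be the set of jobs whose clock rings before the clocks of all other adjacent jobs. Then $J$ is independent, and $P(x\in J)\ge m(x)/\sigma_t(B_x)$. By Proposition~\ref{prop:kraft}(b),
$$
\sum_x\pi(x)\le\sum_xs(x)P(x\in J)=\bE\sum_{x\in J}s(x)\le\eta .
$$
\end{proof}

\begin{proposition}\label{prop:mass}
The total mass of the jobs born at times $0,\dots,t$ is at most $n(1+\eta)^t$.
\end{proposition}
\begin{proof}
This holds for $t=0$. For $t\ge1$, let $v$ range over the jobs fired in step $t$, and $y$ over the jobs born before time $t$. By (\ref{eq:children}) and (\ref{eq:init}), the mass born at time $t$ is at most
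$$
\eta\sum_v\kappa(v)\sigma_{t-1}(B_v)=\eta\sum_ym(y)\sum_{v:\,B_v\in N(B_y)}\kappa(v)\le\eta\sum_ym(y).
$$
The last inequality is Proposition~\ref{prop:kraft}(a), which applies because each $B_y$ is relevant.
\end{proof}

\begin{proposition}\label{prop:lineage}
If $x_1,\dots,x_h$ is the lineage of a job born by time $T$, then
$$
\sum_{i=1}^h\log\frac1{\pi(x_i)}\le \frac T2+O\bigl(L\log(2K/L)\bigr),
$$
where the implied constant does not depend on $T$.
\end{proposition}
\begin{proof}
Let $b_i$ be the birth time of $x_i$, and let $\rho_i=\sigma_{b_i}(B_{x_i})$. Since $\sigma_t(B)$ is nondecreasing in $t$ and $b_i-1\ge b_{i-1}$, equation (\ref{eq:init}) gives $\pi(x_i)\ge s(x_i)^2\rho_{i-1}/\rho_i$ for $i\ge2$. We have $\rho_1\ge1$, and $\rho_h\le n(1+\eta)^T$ by Proposition~\ref{prop:mass}. Hence
$$
\prod_{i=1}^h\frac1{\pi(x_i)}\le\frac{n^2(1+\eta)^T}{\eta}\prod_{i=2}^h\frac1{s(x_i)^2}.
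$$
As $\ell(x_i)=i$, the definition of the shares gives
$$
\prod_{i=2}^h\frac1{s(x_i)}=\eta^{-(h-1)}\cdot\frac{D(\tau_{x_1})}{D(\tau_{x_h})}\cdot\frac{K^{h-1}}{(h-1)!}\cdot\prod_{i=1}^{h-1}r(x_i).
$$
We bound the four factors in turn, using $h\le L\le K$. The first is at most $\eta^{-L}$. The second is at most $e^\lambda2^L$ by (\ref{eq:D}). The third is at most $K^L/L!\le(eK/L)^L$.

For the fourth, the node of every fired job in the family of $x_1$ is a descendant of the node of $x_1$ in $\hat G_T$. By (R2) there are at most $L$ such jobs. The numbers $r(x_i)$ count such jobs in distinct steps, so $\sum_{i<h}r(x_i)\le L$ and $\prod_{i<h}r(x_i)\le2^L$.

The result follows by taking logarithms, since $\log(1+\eta)\le1/2$ and $\ln n\le\lambda\le L$.
\end{proof}

\subsection{Bounding the congestion}
Let $u_t(B)$ be the sum of the levels of the \emph{active} jobs in $N(B)$ in step $t$. We first show that this quantity is matched by actual resamplings.

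\begin{proposition}\label{prop:mark}
Condition on the execution before step $t$, and fix an event $B$. If $Y$ is the number of events of $N(B)$ resampled in step $t$, then $\bE[e^{-Y/2}]\le e^{-u_t(B)/8}$.
\end{proposition}
\begin{proof}
Let $S$ be the set of active jobs in $N(B)$, and write $u=u_t(B)$. For every active job $y$, let $\xi_y$ indicate that $y$ is marked. Call $x\in S$ \emph{free} if no adjacent job of smaller identifier is marked. Let $F$ be the sum of the levels of the free jobs of $S$. Then $Y$ is the sum of $\xi_x$ over these jobs.

Reveal the marks in increasing order of identifier. Whether $x$ is free is known before $\xi_x$ is revealed, and
$$
\bE[e^{-\xi_x+q(x)/2}]=\bigl(1-(1-e^{-1})q(x)\bigr)e^{q(x)/2}\le1 .
$$
It follows that $\bE[e^{-Y+F/2}]\le1$.

For an active job $y$, let $b_y$ be the sum of the levels of the jobs of $S$ adjacent to $y$. Then $u-F\le\sum_y\xi_yb_y$. Since $y$ is active, $b_y\le1/4$. Since the jobs of $S$ are active, $\sum_yq(y)b_y\le u/4$. Using independence and $e^{b/2}-1\le b$ for $0\le b\le1$, we get
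$$
\bE[e^{-F/2}]\le e^{-u/2}\prod_y\bigl(1+q(y)(e^{b_y/2}-1)\bigr)\le e^{-u/4}.
$$
By Cauchy--Schwarz, $\bE[e^{-Y/2}]\le\bE[e^{-Y+F/2}]^{1/2}\,\bE[e^{-F/2}]^{1/2}\le e^{-u/8}$.
\end{proof}

If a job $x$ is alive at time $T$, then at the start of each step $t\le T$ exactly one job of its lineage is alive. We say step $t$ is \emph{congested for $x$} if that job is congested in step $t$.

\begin{proposition}\label{prop:congestion}
With probability at least $1-e^{-\lambda}$, every job alive at time $T$ has at most $2560L$ steps which are congested for it.
\end{proposition}
\begin{proof}
Fix $\tau\in\Gamma^R$. Call an event $B$ \emph{pending} at step $t$ if the number of resamplings of $B$ before step $t$ is less than the number of nodes of $\tau$ labeled $B$. Let $B^*_t$ be a pending event maximizing $u_t$, with ties broken by identifier. Put $U_t=u_t(B^*_t)$, and let $Y_t$ be the number of events of $N(B^*_t)$ resampled in step $t$. If no event is pending, put $U_t=Y_t=0$.

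The event $B^*_t$ is determined before the marks of step $t$ are drawn. Applying Proposition~\ref{prop:mark} to each step gives $\bE\exp\bigl(\sum_{t\le T}(U_t/8-Y_t/2)\bigr)\le1$. By Markov's inequality, with probability at least $1-e^{-2\lambda}$,
\begin{equation}\label{eq:UY}
\sum_{t\le T}U_t\le4\sum_{t\le T}Y_t+16\lambda .
\end{equation}
By (R1), with probability at least $1-e^{-\lambda}$ this holds for all $\tau\in\Gamma^R$ at once. Suppose it does. Let $x$ be alive at time $T$, and take $\tau=\tau_x$, which is a prefix of $\hat G_T\{B_x\}$.

We claim that every resampling counted by $Y_t$ is a node of $\tau$. Since $B^*_t$ is pending, $\tau$ has a node labeled $B^*_t$ which is either its sink or a resampling made in step $t$ or later. The events resampled in step $t$ are independent, so a resampling in $N(B^*_t)$ in step $t$ either is this node or has an edge to it. This proves the claim. Thus $\sum_tY_t\le|\tau|\le L$, and (\ref{eq:UY}) gives $\sum_tU_t\le20L$.

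Now let $B$ be any relevant event. The update rule and Proposition~\ref{prop:arrival} give $c_1(B)\le\eta$ and $c_{t+1}(B)\le c_t(B)/2+2u_t(B)+\eta$. Therefore
$$
c_t(B)\le2\eta+\sum_{j<t}2^{2+j-t}u_j(B).
$$
Let $A_t$ be the event of the job in the lineage of $x$ which is alive at the start of step $t$. The node of this job lies in $\tau$ and is not resampled before step $t$. So $A_t$ is pending at every step $j\le t$, and $u_j(A_t)\le U_j$. Hence
$$
c_t(A_t)\le\frac1{32}+E_t,\qquad\text{where }E_t=\sum_{j<t}2^{2+j-t}U_j .
$$
If step $t$ is congested for $x$, then in particular $c_t(A_t)>1/16$, and so $E_t>1/32$. Since $\sum_{t\le T}E_t\le4\sum_jU_j\le80L$, there are at most $2560L$ such steps.
\end{proof}

\subsection{Termination}

\begin{proof}[Proof of Theorems~\ref{thm:sym} and \ref{thm:shearer}]
By Propositions~\ref{prop:good} and \ref{prop:congestion}, with probability $1-O(n^3e^{-\lambda})$ the table is good and the conclusion of Proposition~\ref{prop:congestion} holds. Suppose that in this case some job is alive at time $T$. Let $x_1,\dots,x_h$ be its lineage, and let $x_i$ be active in $\alpha_i$ steps and congested in $\beta_i$ steps. Then $T=\sum_i(\alpha_i+\beta_i)$.

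A level starts at most $\eta$, and it is doubled only when it is at most $1/4$. So it never exceeds $1/2$, even if we also apply the update in the step when the job fires. Thus $\pi(x_i)2^{\alpha_i-\beta_i}\le1$, that is, $\alpha_i\le\beta_i+\log(1/\pi(x_i))$. By Propositions~\ref{prop:lineage} and \ref{prop:congestion},
$$
T\le2\sum_i\beta_i+\sum_i\log\frac1{\pi(x_i)}\le5120L+\frac T2+O\bigl(L\log(2K/L)\bigr).
$$
This contradicts the choice of $T$. So no job is alive at time $T$, and the output avoids $\cB$.

By Proposition~\ref{prop:local}, the number of rounds is $O(L\log(2K/L))$. This is $O(\epsilon^{-1}\log n)$ in the symmetric case and $O(\epsilon^{-1}\log(2/\epsilon)\log n)$ in general.
\end{proof}

\section{A parallel implementation}\label{sec:pram}

We now prove Theorem~\ref{thm:pram}. Here $K=L=O(\log n)$ and $T=O(\log n)$. In this section, ``constant time'' means $O(1)$ time on a CRCW PRAM with $\poly(n)$ processors and words of $O(\log n)$ bits.

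Conjunctions, disjunctions and maxima of $\poly(n)$ values take constant time. So does counting the ones among $O(\log n)$ bits, using a precomputed table. We also use the result of Ajtai \cite{Ajt} that the number of ones among $\poly(n)$ bits can be approximated within any fixed factor greater than $1$ in constant time.

It follows that, given $k\le\poly(n)$ powers of two with sum $S$, we can find a power of two in $[S,4S]$ in constant time. To do so, choose a power of two between $1/(16k)$ and $1/(8k)$ times the largest term as a unit. Round the terms up to multiples of the unit, write them in unary, approximate the total from above within a factor $3/2$, and round up. We call the result an \emph{estimate} of $S$.

The first stage is the enumeration procedure of Haeupler \& Harris \cite{HH}. We check that each of its iterations takes constant time in this model.

\begin{proposition}\label{prop:enum}
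Under the hypotheses of Theorem~\ref{thm:pram}, the set $\Gamma^R$ can whp be listed in $O(\log n)$ time.
\end{proposition}
\begin{proof}
Let $\mathcal F_k$ be the set of compatible WDs with at most $k$ nodes which are collectible to some event. We have $\bE|\mathcal F_L|\le\sum_BC_1(B)\le18n^3$, so whp $|\mathcal F_L|\le e^\lambda$. For a good table, $\Gamma^R\subseteq\mathcal F_L$.

Represent a WD by the list of its labels in any topological order. For lists of length $O(L)$, the node names, the edges and the cells read by each node can be found in constant time. Hence we can test equality, the prefix relation, collectibility and compatibility in constant time.

The set $\mathcal F_0$ contains only the empty WD. A member of $\mathcal F_{k+1}$ with one sink arises by appending a label to a member of $\mathcal F_k$. A member $G$ with sinks $v_1,\dots,v_j$, where $j\ge2$, is the union of the prefixes $G(\{v_1\})$ and $G(\{v_2,\dots,v_j\})$, both of which lie in $\mathcal F_k$. It is represented by the list of the first, followed by the nodes of the second which are not in the first.

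So, given $\mathcal F_k$ in an array of polynomial length, we form all lists of these two kinds, together with the empty list. We keep those which represent members of $\mathcal F_{k+1}$, and remove duplicates by comparing all pairs. We then write the survivors to random cells of an array of length $\Theta(e^{3\lambda})$. A collision has probability $O(e^{-\lambda})$. Each of the $L$ iterations takes constant time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pram}]
After listing $\Gamma^R$, we run Algorithm~\ref{alg:main} with the sums defining $D$, $r$, $\sigma_t$ and $c_t$ replaced by estimates. We round $\ell(v)/K$ and $\eta/n$ down to powers of two, and divide the formula for $m(x)$ in (\ref{eq:init}) by $4$. All shares, masses and levels are now powers of two, which we store by their exponents.

We check that the analysis still applies; here $\sigma_t$ and $c_t$ denote the exact sums of the modified masses and levels. Inequality (\ref{eq:children}) still holds, and the upper bound in (\ref{eq:D}) grows by a factor of at most $4^L$. The values of $\kappa$, $m$ and $\pi$ are at most those given by their formulas, and at least a constant fraction of them. So Propositions~\ref{prop:kraft}, \ref{prop:arrival} and \ref{prop:mass} are unchanged, and the bound in Proposition~\ref{prop:lineage} grows by $O(L)$. An active job has $c_t\le1/4$ and a congested job has $c_t>1/16$. These are the only properties of the threshold used in Section~\ref{sec:analysis}. Thus $O(\log n)$ steps suffice whp.

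The values of $D$ are computed in $L$ constant-time iterations, in decreasing order of size. To find the WD of a new job $x$, we flag those members of $\Gamma^R$ which are WDs of fired jobs. Consider the compatible $\tau\in\Gamma(B_x)$ whose proper single-sink prefixes are all flagged. Removing the sink from such a $\tau$ leaves a prefix of the history collectible to $B_x$. Hence $\tau_x$ is the unique largest of them, and it can be found in constant time.

By Proposition~\ref{prop:lineage} and the update rule, every level is at least $2^{-O(\log n)}$, so a mark needs $O(1)$ random words. The remaining operations in a step are estimates, minima and Boolean tests. Each step therefore takes constant time, and the total time is $O(\log n)$.
\end{proof}

\end{document}
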